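\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\let\epsilon\varepsilon
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cb}{\mathrm{cb}}
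\newcommand{\AP}{\mathrm{AP}}
\newcommand{\hh}{\mathsf{h}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title{Multipliers on higher rank lattices and the Coxeter number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in a connected simple Lie group $G$ with finite centre and real rank at least two. We show that $L_p(\widehat{\Gamma})$ fails the completely bounded approximation property for
\[
p>2+\frac{2}{\hh-2},
\]
where $\hh$ is the dual Coxeter number of $G$ if $G$ is split or complex, and the Coxeter number of its restricted Weyl group otherwise. The obstruction already holds for Schur multipliers. This disproves Parcet's conjecture that their critical exponent is given by the real rank.

We further construct explicit Fourier multipliers on $\SL(n,\Z)$, for every $n\geq3$, whose $L_p$-bounds cannot be obtained by interpolation between $p=2$ and $p=\infty$. This answers a question of Caspers, Janssens, Krishnaswamy-Usha and Miaskiwskyi. For $p\geq4$ we determine the optimal growth exponent of Schur multipliers that cut off the norm balls of $\SL(n,\Z)$, and show that these symbols attain it.
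\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a discrete group and let $L_p(\widehat\Gamma)$ be the noncommutative $L_p$-space of its von Neumann algebra. A function $m$ on $\Gamma$ is a {\it $p$-multiplier} if $T_m:\lambda(g)\mapsto m(g)\lambda(g)$ is bounded on $L_p(\widehat\Gamma)$. By the work of De Canni\`ere, Cowling and Haagerup \cite{DCH}, \cite{CH}, lattices in real rank one have finitely supported multipliers that converge to the identity with uniform complete bounds. Lafforgue and de la Salle \cite{LdlS} discovered that this is impossible for $\SL(3,\Z)$ once $p>4$.

Their obstruction concerns Schur multipliers. For a continuous function $m$ on a locally compact group $G$, write $\Vert m\Vert_{S_p}$ for the complete bound of the Schur multiplier $(m(g^{-1}h))_{g,h}$ on the Schatten class $S_p$. We say that $G$ has $\AP_p$ (written $\AP^{\rm Schur}_{p,\cb}$ in \cite{LdlS}) if there is a net in the Fourier algebra $A(G)\subseteq C_0(G)$ which is bounded in this norm and converges to $1$ uniformly on compact sets. Higher rank simple Lie groups fail $\AP_p$ for large $p$ \cite{LdlS}, \cite{dL}, and $\SL(2k+1,\R)$ fails it for $p>2+2/k$ \cite{dLdlS}.

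The supremum of the exponents for which $\AP_p$ holds has attracted attention as a possible means of telling apart the von Neumann algebras of higher rank lattices. A conjecture of Parcet \cite[Conjecture 3.5]{Parcet} predicts it from the real rank. In real rank two the predicted value is $4$, and Lai and Liu \cite{LL} recently proved that $\SL(3,\R)$ does have $\AP_4$. Positive results in large rank would imply forms of the Kakeya conjecture \cite{dlS}.

\vspace{0.3cm}

A complementary problem is to construct multipliers on these lattices. Caspers, Janssens, Krishnaswamy-Usha and Miaskiwskyi \cite{CJKM} ask for {\it genuine} $p$-multipliers on $\SL(n,\Z)$, $n\geq3$. These should decay, their support should generate the group, and their bounds should come neither from the triangle inequality nor from interpolation between $p=2$ and $p=\infty$. The route proposed in \cite{CJKM} is to restrict multipliers from $\SL(n,\R)$ by a local version of the de Leeuw theorem of \cite{CPPR}, at a cost that is polynomial in the size of the support. Estimates for Schur multipliers do not settle the question, since Fourier--Schur transference fails for some nonamenable groups \cite{GPPW}.

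\vspace{0.3cm}

This paper addresses both problems. Our first result involves the following number.

\begin{definition}
Let $G$ be a connected simple Lie group with finite centre and real rank at least two. If its Lie algebra is split or complex, let $\hh(G)$ be its dual Coxeter number. Otherwise let $\hh(G)$ be the Coxeter number of the restricted Weyl group. Set
\[
p_G=2+\frac{2}{\hh(G)-2}.
\]
\end{definition}

As in \cite{CJKM} we write $B_\rho^G=\{g\in G\mid\Vert\Ad_g\Vert\leq\rho\}$.

\vspace{0.3cm}

\noindent{\bf Theorem A.}
Let $p_G<p<\infty$. There are $c,\epsilon>0$ such that for all $\rho\geq1$ and all $m\in C_0(G)$ with $|m-1|\leq\frac12$ on $B_\rho^G$ we have
\[
\Vert m\Vert_{S_p}\geq c\rho^\epsilon.
\]
Hence $G$ and its lattices $\Gamma$ fail $\AP_p$, and $L_p(\widehat\Gamma)$ has neither the completely bounded nor the operator space approximation property. The same holds for the conjugate exponent.

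\vspace{0.3cm}

Some values are listed below, where $r$ is the real rank.
\[
\begin{array}{l|c|c}
G&\hh(G)&p_G\\ \hline
\SL(r+1,\R),\ \Sp(2r,\R)&r+1&2+2/(r-1)\\
\SO_0(r,r),\ r\geq3&2r-2&2+1/(r-2)\\
\SO_0(r,r+1)&2r-1&2+2/(2r-3)\\
\SU(r,s),\ \Sp(r,s),\ \SO_0(r,s+2),\ s\geq r&2r&2+1/(r-1)\\
\text{split }G_2,\ F_4,\ E_6,\ E_7,\ E_8&4,\ 9,\ 12,\ 18,\ 30&3,\ \frac{16}{7},\ \frac{11}{5},\ \frac{17}{8},\ \frac{29}{14}
\end{array}
\]
In particular $\SU(2,2)$ and the split group $G_2$ have real rank two and fail $\AP_p$ for every $p>3$. This disproves Parcet's conjecture. Together with \cite{LL} it shows that the critical exponent is not a function of the real rank at all.

The proof builds on Lafforgue's strategy \cite{Laf} of summing local H\"older estimates along a path to infinity. Our local estimates come from approximate Heisenberg groups whose centre is a simple root space. Their dimension is that of a nilpotent orbit minus one, and this is how the Coxeter number enters.

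\vspace{0.3cm}

Next we turn to $\SL(n,\R)$, $n\geq3$, and the symbols
\begin{equation}\label{Eqn=Symbol}
m_\rho(g)=\det(1+\rho^{-2}g^{T}g)^{-\frac12},\qquad\rho>0.
\end{equation}
Interpolation gives the bound $C\rho^{\frac n2-\frac np}$ on $L_p$, $p\geq2$. We improve it by a power of $\rho$.

\vspace{0.3cm}

\noindent{\bf Theorem B.}
Let $\Gamma<\SL(n,\R)$ be any countable subgroup with the discrete topology, for instance $\SL(n,\Z)$. For $4\leq p<\infty$, $\epsilon>0$ and $\rho\geq1$ we have
\[
\Vert T_{m_\rho|_\Gamma}:L_p(\widehat\Gamma)\rightarrow L_p(\widehat\Gamma)\Vert_{\cb}\leq C_{n,\epsilon}\,\rho^{\frac n2-\frac np-\frac{n}{(n-1)p}+\epsilon}.
\]

\vspace{0.3cm}

For Schur multipliers we find the exact exponent. Call a uniformly bounded family $(\varphi_\rho)_{\rho\geq1}$ of functions on a subgroup of $\SL(n,\R)$ a {\it cutoff} if $\varphi_\rho(g)\rightarrow1$ as $\Vert g\Vert/\rho\rightarrow0$ and $\varphi_\rho(g)\rightarrow0$ as $\Vert g\Vert/\rho\rightarrow\infty$. The family \eqref{Eqn=Symbol} is an example.

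\vspace{0.3cm}

\noindent{\bf Theorem C.}
Let $G=\SL(n,\R)$ and set
\[
\sigma(p)=\frac n2\Big(1-\frac{p_G}{p}\Big)=\frac n2-\frac np-\frac{n}{(n-2)p}.
\]
\begin{itemize}
\item[(i)] For $4\leq p\leq\infty$, $\epsilon>0$ and $\rho\geq1$ we have $\Vert m_\rho\Vert_{S_p}\leq C_{n,\epsilon}\,\rho^{\sigma(p)+\epsilon}$.
\item[(ii)] For $p_G<p\leq\infty$ and every cutoff $(\varphi_\rho)$ on a lattice in $G$ there is $c>0$ such that $\Vert\varphi_\rho\Vert_{S_p}\geq c\rho^{\sigma(p)}$ for all large $\rho$.
\end{itemize}

\vspace{0.3cm}

The proof of (ii) also shows that the bound of Theorem B cannot be reached by interpolation (Remark \ref{Rmk=Genuine}). Two questions are left open. We do not prove that $\AP_p$ holds for $2<p<p_G$, although Theorem C supports this for $\SL(n,\R)$, since $\sigma$ vanishes exactly at $p_G$. We also do not decide whether $n-1$ can be replaced by $n-2$ in Theorem B, which by (ii) would be optimal for lattices.

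\vspace{0.3cm}

\noindent{\it Structure of the paper.} Section \ref{Sect=Prelim} collects standard facts on multipliers. Theorems B and C are proved in Sections \ref{Sect=B} and \ref{Sect=C}. The Lie theory is confined to Sections \ref{Sect=A} and \ref{Sect=Key}, which prove Theorem A and depend only on Section \ref{Sect=Prelim}.

\section{Fourier and Schur multipliers}\label{Sect=Prelim}

We write $a\lesssim b$ for $a\leq Cb$. The constant may depend on the ambient Lie group, on exponents and on fixed auxiliary functions, but never on scale parameters or on the size of matrix amplifications.

\subsection{Fourier multipliers}
Let $\Gamma$ be a countable discrete group. We work with finite sums $x=\sum_gx_g\otimes\lambda(g)$ with $x_g\in M_N(\C)$, and call $\{g\mid x_g\neq0\}$ the frequency support of $x$. Thus $\Vert x\Vert_2^2=\sum_g\Vert x_g\Vert_2^2$. The complete bound $\Vert T_m\Vert_{\cb,p}$ is the best constant in $\Vert\sum_g m(g)x_g\otimes\lambda(g)\Vert_p\leq C\Vert x\Vert_p$ for all $N$ and $x$. We refer to \cite{PX} for noncommutative $L_p$-spaces and their interpolation.

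We have $\Vert T_m\Vert_{\cb,2}=\Vert m\Vert_\infty$. If $m(g)=\langle\pi(g)\xi,\eta\rangle$ for a unitary representation $\pi$, then $\Vert T_m\Vert_{\cb,p}\leq\Vert\xi\Vert\Vert\eta\Vert$ for $2\leq p\leq\infty$, by \cite{DCH} and interpolation.

\subsection{Crossed products}
Let $\Gamma$ act on a $\sigma$-finite measure space $\Omega$, preserving the measure. Then $L_\infty(\Omega)\rtimes\Gamma$ is semi-finite and contains $\cL(\Gamma)$. We have $\lambda(g)f\lambda(g)^\ast=f(g^{-1}\,\cdot\,)$ for $f\in L_\infty(\Omega)$, and
\[
\Big\Vert\sum_gX_g\lambda(g)\Big\Vert_2^2=\sum_g\int_\Omega\Vert X_g(\omega)\Vert_2^2\,d\omega
\]
for matrix valued functions $X_g$.

\subsection{Schur multipliers}
For $m\in C_b(G)$, the norm $\Vert m\Vert_{S_p}$ is the supremum of the $S_p$-multiplier norms of the finite matrices $(m(g_ih_j))_{i,j}$, where $g_i,h_j\in G$ and repetitions are allowed. If $g,h$ are continuous maps from boxes $\Omega_1,\Omega_2$ in Euclidean space or from spheres into $G$, then multiplication of kernels by $m(g(\omega_1)h(\omega_2))$ has norm at most $\Vert m\Vert_{S_p}$ on $S_p(L_2(\Omega_2),L_2(\Omega_1))$. Both facts follow from \cite[Theorem 1.19]{LdlS}.

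This norm dominates $\Vert m\Vert_\infty$, is the same for conjugate exponents, and does not increase under averages of left and right translates. For discrete groups \cite{NR} gives
\begin{equation}\label{Eqn=Transference}
\Vert m\Vert_{S_p}\leq\Vert T_m\Vert_{\cb,p}.
\end{equation}

\subsection{Lattices}\label{Sect=Lattices}
Let $\Gamma<G$ be a lattice and let $\Omega$ be a Borel fundamental domain of measure $1$. Write $g\omega=(g\cdot\omega)c(g,\omega)$ with $g\cdot\omega\in\Omega$ and $c(g,\omega)\in\Gamma$. Following Haagerup \cite{Haa}, set
\[
\widetilde m(g)=\int_\Omega m(c(g,\omega))\,d\omega,\qquad m\in\ell_\infty(\Gamma).
\]
This function is continuous. Since $\widetilde m(gh)=\int_\Omega m(c(g,\omega)c(h^{-1},\omega)^{-1})\,d\omega$, we have $\Vert\widetilde m\Vert_{S_p}\leq\Vert m\Vert_{S_p}$.

We also use two results of Lafforgue and de la Salle. A lattice has $\AP_p$ if and only if $G$ does \cite[Theorem 2.5]{LdlS}. If $1<p<\infty$ and $L_p(\widehat\Gamma)$ has the operator space or the completely bounded approximation property, then $\Gamma$ has $\AP_p$ \cite[Corollary 3.13]{LdlS}.

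\section{Theorem B: Fourier multipliers on subgroups of $\SL(n,\R)$}\label{Sect=B}

Fix $n\geq3$ and a countable subgroup $\Gamma<\SL(n,\R)$. We study the symbols
\[
m_{k,\mu}(g)=\int_{\R^n}k(gv)\mu(v)\,dv.
\]
They are coefficients of the unitary representation on $L_2(\R^n)$, so that
\begin{equation}\label{Eqn=Trivial}
\Vert T_{m_{k,\mu}}\Vert_{\cb,p}\leq\Vert k\Vert_2\Vert\mu\Vert_2,\qquad2\leq p\leq\infty.
\end{equation}
Our goal is to improve this at $p=4$. Fourth moments are also the tool of \cite{LL} for Schur multipliers on $\SL(3,\R)$. Here we split a square into near and far frequencies, in the spirit of the Stein--Tomas argument \cite{Tomas}. Both parts are estimated equivariantly, so amenability is not needed.

\subsection{A volume estimate}
We equip $\GL(n,\R)$ with the Haar measure $|\det\omega|^{-n}d\omega$, where $d\omega$ is Lebesgue measure on matrices.

\begin{lemma}\label{Lem=Volume}
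Fix $j\in\{1,2\}$, $C_0\geq1$ and $0<\epsilon<1$. For every $j$-dimensional subspace $W\subseteq\R^n$ and every $Q\geq1$, the set
\[
\{\omega\in\GL(n,\R)\mid\Vert\omega\Vert\leq2,\ |\det\omega|\geq Q^{-1},\ \Vert\omega^{-1}|_W\Vert\leq C_0\}
\]
has Haar measure $\lesssim Q^{n-j-1+\epsilon}$.
\end{lemma}

\begin{proof}
After a rotation, $W$ is spanned by $e_1,\ldots,e_j$. Let $\omega_1,\ldots,\omega_n$ be the rows of $\omega$. By Jacobi's formula for complementary minors,
\[
|\omega_{j+1}\wedge\ldots\wedge\omega_n|=|\det\omega|\,|\omega^{-1}e_1\wedge\ldots\wedge\omega^{-1}e_j|\leq C_0^j|\det\omega|.
\]
With $b=j+1-\epsilon$, the measure is therefore
\[
\lesssim Q^{n-b}\int_{\Vert\omega\Vert\leq2}|\omega_{j+1}\wedge\ldots\wedge\omega_n|^{-b}\,d\omega.
\]
The length of this wedge is the product of the distances of its factors to the span of the preceding ones. These spans have codimension at least $j+1>b$. Integrating one row at a time, starting from the last, shows that the integral is finite.
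\end{proof}

\subsection{The estimate on $L_4$}

\begin{proposition}\label{Prop=L4}
Let $k$ be smooth and supported in a compact set $S\subseteq\R^n\setminus\{0\}$. Let $\mu\geq0$ satisfy $\Vert\mu\Vert_1\leq1$ and $\Vert\mu\Vert_2^2\leq V$, where $V\geq1$. Let $0<\epsilon<1$.
\begin{itemize}
\item[(i)] For all $x$ we have $\Vert T_{m_{k,\mu}}x\Vert_4^4\leq CV^{\frac{n-2}{n-1}+\epsilon}\Vert x\Vert_4^4$.
\item[(ii)] Suppose that $S\cap\R e_1=\emptyset$ and that $|g'g^{-1}e_1|\leq4$ for all $g,g'$ in the frequency support of $x$. Then $\Vert T_{m_{k,\mu}}x\Vert_4^4\leq CV^{\frac{n-3}{n-2}+\epsilon}\Vert x\Vert_4^4$.
\end{itemize}
The constant $C$ depends only on $n,\epsilon,S$ and on bounds for finitely many derivatives of $k$.
\end{proposition}

\begin{proof}
Put $j=1$ in case (i) and $j=2$ in case (ii). For $v\in\R^n$ set
\[
x^v=\sum_gk(gv)x_g\otimes\lambda(g),\qquad y^v=x^v(x^v)^\ast,\qquad y=\int y^v\mu(v)\,dv.
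\]
Then $T_{m_{k,\mu}}x=\int x^v\mu(v)dv$, and the operator Cauchy--Schwarz inequality gives
\begin{equation}\label{Eqn=Square}
\Vert T_{m_{k,\mu}}x\Vert_4^4\leq\Vert y\Vert_2^2=\sum_h\Vert y_h\Vert_2^2.
\end{equation}
The coefficients of $y^v$ are
\[
y^v_h=\sum_gk_h(gv)\,x_gx_{h^{-1}g}^\ast,\qquad k_h(u)=k(u)\overline{k(h^{-1}u)}.
\]
Only quotients $h=gg'^{-1}$ of elements of the frequency support contribute, and we restrict to these. Let $\omega_h$ be the positive definite matrix determined by
\begin{equation}\label{Eqn=Omega}
|\omega_h^{-1}u|^2=|u|^2+|h^{-1}u|^2,\qquad u\in\R^n.
\end{equation}
Then $\Vert\omega_h\Vert\leq1$ and $\Vert h^{-1}\omega_h\Vert\leq1$. Choose $C_1\geq10$ with $|u|\leq C_1/4$ on $S$, so that
\begin{equation}\label{Eqn=Support}
k_h(u)\neq0\quad\Longrightarrow\quad|\omega_h^{-1}u|\leq C_1/2.
\end{equation}
We fix $Q\geq1$ and split the sum \eqref{Eqn=Square} according to the size of $\det\omega_h$.

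\vspace{0.2cm}

\noindent{\it The terms with $\det\omega_h<Q^{-1}$.} By \eqref{Eqn=Support} we have $\Vert k_h\Vert_2^2\lesssim Q^{-1}$. Substituting $u=gv$ gives
\[
y_h=\int k_h(u)\Phi_h(u)\,du,\qquad\Phi_h(u)=\sum_g\mu(g^{-1}u)\,x_gx_{h^{-1}g}^\ast.
\]
Let $\psi(l)=\int\mu(v)\mu(l^{-1}v)dv$, so that $0\leq\psi\leq V$. Expanding the square and using cyclicity of the trace,
\[
\begin{split}
\sum_h\int\Vert\Phi_h(u)\Vert_2^2\,du
&=\sum_{h,g,l}\psi(l)\Tr(x_{gl}^\ast x_g\,x_{h^{-1}g}^\ast x_{h^{-1}gl})\\
&=\sum_l\psi(l)\Vert(x^\ast x)_l\Vert_2^2\leq V\Vert x\Vert_4^4.
\end{split}
\]
By the Cauchy--Schwarz inequality in $u$ we obtain
\begin{equation}\label{Eqn=Far}
\sum_{\det\omega_h<Q^{-1}}\Vert y_h\Vert_2^2\lesssim VQ^{-1}\Vert x\Vert_4^4.
\end{equation}

\noindent{\it The terms with $\det\omega_h\geq Q^{-1}$.} Fix $v$, and let $\Gamma$ act on $\Omega=\GL(n,\R)$ by left multiplication. Set
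\[
A=\{\omega\mid\Vert\omega\Vert\leq2,\ |\det\omega|\geq2^{-n}Q^{-1}\},\qquad B=\{\omega\mid|\omega^{-1}v|\leq C_1\}.
\]
In case (ii) we add the condition $|\omega^{-1}e_1|\leq C_1$ to the definition of $A$. Consider the linear map $J(x)=1_A\,x^v\,1_B$ with values in $M_N(\C)\otimes(L_\infty(\Omega)\rtimes\Gamma)$. Its coefficients are
\[
J(x)_g(\omega)=1_A(\omega)\,k(gv)\,1_B(g^{-1}\omega)\,x_g.
\]
We first estimate $J$ without any condition on the frequency support.

The function $(\omega,w)\mapsto k(\omega w)$ is smooth on $M_n(\R)\times\R^n$. Multiplying it by a bump function and taking a Fourier series, we may write
\[
k(\omega w)=\sum_ia_i(\omega)b_i(w)\quad\text{for }\Vert\omega\Vert\leq2,\ |w|\leq C_1,\qquad\sum_i\Vert a_i\Vert_\infty\Vert b_i\Vert_\infty\lesssim1.
\]
Put $b_i'(\omega)=b_i(\omega^{-1}v)$. Since $gv=\omega\,(g^{-1}\omega)^{-1}v$, we have $J(x)=\sum_i(1_Aa_i)\,x\,(1_Bb_i')$. Hence $\Vert J(x)\Vert_\infty\lesssim\Vert x\Vert_\infty$.

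If $J(x)_g(\omega)\neq0$, then $u=gv\in S$, $\omega\in A$ and $|\omega^{-1}u|\leq C_1$. By the assumptions on $S$, the map $\omega^{-1}$ is then uniformly bounded on $\R u$ in case (i), and on $\R u+\R e_1$ in case (ii). So Lemma \ref{Lem=Volume} gives $\Vert J(x)\Vert_2^2\lesssim Q^{n-j-1+\epsilon}\Vert x\Vert_2^2$. By interpolation,
\begin{equation}\label{Eqn=J}
\Vert J(x)\Vert_4^4\lesssim Q^{n-j-1+\epsilon}\Vert x\Vert_4^4.
\end{equation}

Now we return to the given $x$. We have
\[
(J(x)J(x)^\ast)_h(\omega)=1_A(\omega)1_A(h^{-1}\omega)\sum_gk_h(gv)\,1_B(g^{-1}\omega)\,x_gx^\ast_{h^{-1}g}.
\]
Let $U=\{\omega\mid\Vert\omega\Vert,\Vert\omega^{-1}\Vert\leq2\}$. Suppose that $\det\omega_h\geq Q^{-1}$ and $\omega\in\omega_hU$. Then $\omega$ and $h^{-1}\omega$ belong to $A$; in case (ii) this uses \eqref{Eqn=Omega} with $u=e_1$ and $u=he_1$, together with $|h^{\pm1}e_1|\leq4$. By \eqref{Eqn=Support} we also have $g^{-1}\omega\in B$ whenever $k_h(gv)\neq0$. So the coefficient above equals $y_h^v$ on $\omega_hU$, whose Haar measure is positive and independent of $h$. It follows that
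\[
\sum_{\det\omega_h\geq Q^{-1}}\Vert y_h^v\Vert_2^2\lesssim\Vert J(x)J(x)^\ast\Vert_2^2=\Vert J(x)\Vert_4^4.
\]
The estimate \eqref{Eqn=J} is uniform in $v$, so by convexity
\begin{equation}\label{Eqn=Near}
\sum_{\det\omega_h\geq Q^{-1}}\Vert y_h\Vert_2^2\lesssim Q^{n-j-1+\epsilon}\Vert x\Vert_4^4.
\end{equation}
Adding \eqref{Eqn=Far} and \eqref{Eqn=Near} with $Q=V^{1/(n-j)}$ proves both statements.
\end{proof}

\subsection{Proof of Theorem B}\label{Sect=ProofB}
Let $\mu_t(v)=(2\pi)^{-n/2}t^ne^{-t^2|v|^2/2}$. This is a probability density with $\Vert\mu_t\Vert_2^2\leq t^n$, and
\[
m_\rho(g)=\int e^{-|gv|^2/2}\mu_\rho(v)\,dv.
\]
So \eqref{Eqn=Trivial} gives $\Vert T_{m_\rho}\Vert_{\cb,\infty}\lesssim\rho^{n/2}$. Fix a smooth $\chi\geq0$ supported in $[\frac12,2]$ with $\sum_{i\in\Z}\chi(2^{-i}s)=1$ for $s>0$. Then
\begin{equation}\label{Eqn=Dyadic}
m_\rho=\sum_{i\in\Z}2^{-n\max(i,0)}\,m_{k_i,\mu_{2^i\rho}},\qquad k_i(u)=2^{n\max(i,0)}\chi(|u|)e^{-4^i|u|^2/2}.
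\end{equation}
The $k_i$ are supported in a fixed annulus, and each of their derivatives is bounded uniformly in $i$. We apply \eqref{Eqn=Trivial} to the terms with $2^i\rho<1$, and Proposition \ref{Prop=L4}(i) with $V=(2^i\rho)^n$ to the others. Summing the geometric series gives
\[
\Vert T_{m_\rho}\Vert_{\cb,4}\lesssim\rho^{\frac{n(n-2)}{4(n-1)}+\epsilon}
\]
for every $\epsilon>0$. This is the theorem for $p=4$. Interpolation with $p=\infty$ gives the remaining exponents. \qed

\begin{example}
Integrating $m_\rho$ against $\rho^{-s-1}d\rho$ over $(0,\infty)$ yields a multiple of the spherical function
\[
\phi_s(g)=\int_{S^{n-1}}|gv|^{-s}\,dv.
\]
By Theorem B for $\rho\geq1$ and \eqref{Eqn=Trivial} for $\rho<1$, it is a completely bounded $p$-multiplier on $\SL(n,\Z)$ whenever $4\leq p<\infty$ and $\frac n2-\frac{n^2}{(n-1)p}<s<\frac n2$.
\end{example}

\section{Theorem C: The sharp exponent for Schur multipliers}\label{Sect=C}

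\subsection{Proof of the upper bound}
The function $m_\rho$ is bi-invariant under $\SO(n)$. By the Iwasawa decomposition, every matrix $(m_\rho(g_ih_j))_{i,j}$ can be realized with $g_i,h_j$ upper triangular with positive diagonal. In view of \eqref{Eqn=Transference}, it suffices to bound $T_{m_\rho}$ uniformly over countable groups $\Gamma$ of such matrices. By \eqref{Eqn=Dyadic} and the argument of Section \ref{Sect=ProofB}, it is enough to show that
\begin{equation}\label{Eqn=Triangular}
\Vert T_{m_{k,\mu_t}}\Vert_{\cb,4}\lesssim t^{\frac{n(n-3)}{4(n-2)}+\epsilon},\qquad t\geq1,
\end{equation}
uniformly for $k$ in the family $(k_i)$.

Let $\mu_{t,l}$ be the restriction of $\mu_t$ to $\{2^l\leq t|v_n|<2^{l+1}\}$, and decompose
\[
m_{k,\mu_t}=\sum_{i,j,l\in\Z}m_{ijl},\qquad m_{ijl}(g)=\chi(2^{-i}g_{11})\chi(2^{-j}g_{nn})\,m_{k,\mu_{t,l}}(g).
\]
As $g\mapsto g_{11}$ and $g\mapsto g_{nn}$ are homomorphisms, Fourier inversion shows that the first two factors are multipliers with uniform complete bounds on every $L_p$.

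Put $a=2^{j+l}/t$. The pairs $(g,v)$ that contribute to $m_{ijl}$ satisfy $a/2\leq|(gv)_n|\leq4a$ and $|gv|\leq2$, so we may assume that $a\leq4$. Fix $\zeta\in C_c^\infty(\R\setminus\{0\})$ with $\zeta(s)=1$ for $\frac12\leq|s|\leq4$. Set
\[
d=\diag(1,\ldots,1,a),\qquad k'(u)=k(du)\zeta(u_n),\qquad\mu'(v)=a\mu_{t,l}(dv).
\]
On the support of the second factor we have $m_{k,\mu_{t,l}}(g)=m_{k',\mu'}(d^{-1}gd)$. The functions $k'$ have uniformly bounded derivatives and are supported in a fixed compact set disjoint from $\R e_1$. Moreover $\Vert\mu'\Vert_1\leq1$ and $\Vert\mu'\Vert_2^2\leq4t^n$. The first factor ensures the condition on the frequency support in Proposition \ref{Prop=L4}(ii). Applying that proposition to $d^{-1}\Gamma d$, we find that each $m_{ijl}$ satisfies \eqref{Eqn=Triangular}.

It remains to sum over $i,j,l$. We have $\Vert\mu_{t,l}\Vert_1\lesssim2^{-|l|}$, and the $\mu_t$-measure of $\{v\mid|gv|\leq2\}$ is $\lesssim t/\Vert g\Vert$. Further, $g_{11}$ and $g_{nn}$ lie between $\Vert g\Vert^{1-n}$ and $\Vert g\Vert$. With $M=\max(|i|,|j|,|l|)$ this gives $\Vert m_{ijl}\Vert_\infty\lesssim t2^{-M/n}$. Interpolating with \eqref{Eqn=Trivial} at $p=\infty$,
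\[
\Vert T_{m_{ijl}}\Vert_{\cb,4}\lesssim t^{\frac n4+\frac12}2^{-\frac{M}{2n}}.
\]
For a large constant $C$, the terms with $M>C\log(2t)$ therefore have bounded sum. There are $O(\log^3(2t))$ other terms, and \eqref{Eqn=Triangular} follows. \qed

\subsection{Proof of the lower bound}
We use the spherical estimate underlying \cite{dLdlS} and \cite{PRS}, in the form of a finite difference.

\begin{lemma}\label{Lem=Sphere}
Let $2+\frac2{n-2}<p\leq\infty$. Let $f\in C[-1,1]$ be such that $f(\langle\xi,\eta\rangle)$ is a Schur multiplier of norm at most $1$ on $S_p(L_2(S^{n-1}))$. Then for $0<\delta\leq\frac1{4n}$,
\[
\Big|\sum_{i=0}^n(-1)^i\binom nif(i\delta)\Big|\lesssim\delta^{\frac{n-2}2-\frac{n-1}p}.
\]
\end{lemma}

\begin{proof}
Let $A_s$ be the operator that averages over $\{\eta\mid\langle\xi,\eta\rangle=s\}$. It acts on the spherical harmonics of degree $q$, a space of dimension $O((1+q)^{n-2})$, by the Gegenbauer polynomial $P_q(s)$ normalized by $P_q(1)=1$. For $|s|\leq\frac12$ and $0\leq i\leq n$ we have the classical bound $|P_q^{(i)}(s)|\lesssim(1+q)^{i-\frac{n-2}2}$, see \cite{Szego}. So for $|s|\leq\frac14$ the eigenvalues of $D_s=\sum_i(-1)^i\binom niA_{s+i\delta}$ are
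\[
O\big((1+q)^{-\frac{n-2}2}\min(1,(1+q)\delta)^n\big).
\]
Summing gives $\Vert D_s\Vert_p\lesssim\delta^{\frac{n-2}2-\frac{n-1}p}$.

Let $\kappa$ be a continuous probability density supported near $0$. Then $\int D_s\kappa(s)ds$ has a bounded kernel. Its image under the multiplier acts on the constants by the scalar $\int\sum_i(-1)^i\binom nif(s+i\delta)\kappa(s)ds$. We conclude by letting $\kappa$ concentrate at $0$.
\end{proof}

\begin{proof}[Proof of Theorem C(ii)]
Let $\psi_\rho$ be obtained by averaging the induced function $\widetilde{\varphi_\rho}$ of Section \ref{Sect=Lattices} over $\SO(n)$ on both sides. Then $\Vert\psi_\rho\Vert_{S_p}\leq\Vert\varphi_\rho\Vert_{S_p}$. Outside a set of $\omega$ of arbitrarily small measure, both $\omega$ and $g\cdot\omega$ lie in a compact set independent of $g$, so that $\Vert c(g,\omega)\Vert$ is comparable to $\Vert g\Vert$. Hence $(\psi_\rho)$ is a cutoff on $G$.

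For $L\geq2$ let $a=L^{-1/n}\diag(L,1,\ldots,1)$. A $2\times2$ computation shows that for $w\in\SO(n)$ the singular values of $awa$ are
\[
L^{-2/n}(Le^\tau,Le^{-\tau},1,\ldots,1),\qquad2\sinh\tau=(L-L^{-1})|w_{11}|.
\]
So $\psi_\rho(awa)=f(w_{11})$ for a continuous function $f$, and $f(\langle\xi,\eta\rangle)$ has multiplier norm at most $\Vert\varphi_\rho\Vert_{S_p}$. Further, $\Vert awa\Vert=L^{1-2/n}$ if $w_{11}=0$, and in general $\Vert awa\Vert\geq\frac12L^{2-2/n}|w_{11}|$.

Take $L^{1-2/n}=c_0\rho$ and $\delta=C_0/L$, where first $c_0$ is chosen small and then $C_0$ large. For large $\rho$ the cutoff property gives $|f(0)-1|\leq\frac14$ and $|f(i\delta)|\leq2^{-n-2}$ for $1\leq i\leq n$. The finite difference in Lemma \ref{Lem=Sphere} then has modulus at least $\frac12$, whence
\[
\Vert\varphi_\rho\Vert_{S_p}\geq cL^{\frac{n-2}2-\frac{n-1}p}=c'\rho^{\sigma(p)}.\qedhere
\]
\end{proof}

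\begin{remark}\label{Rmk=Genuine}
Take $\Gamma=\SL(n,\Z)$ and $\varphi_\rho=m_\rho|_\Gamma$. For fixed $L$ and $\delta$, the finite difference above is a linear functional of the symbol on $\Gamma$. It has norm at most $2^n$ on $\ell_\infty(\Gamma)$, and norm $O(\rho^{-n/2})$ on the completely bounded $\infty$-multipliers. So $m_\rho|_\Gamma$ has norm at least $c\rho^{\frac n2-\frac np}$ in every real or complex interpolation space of parameter $1-\frac2p$ between these two spaces.

Theorem B beats this by a power of $\rho$ for $4\leq p<\infty$, and hence, interpolating with $p=2$, for all $2<p<\infty$. Moreover $m_\rho|_\Gamma$ has full support, tends to $0$ at infinity, and is not summable, as one sees on an elementary unipotent subgroup. These multipliers are therefore genuine in the sense of \cite{CJKM}.
\end{remark}

\section{Theorem A: The Coxeter number obstruction}\label{Sect=A}

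Let $G$ be as in Theorem A, with Lie algebra $\fg$ and real rank $r$. Write $\hh=\hh(G)$ and fix $p_G<p<\infty$.

\subsection{Nilpotent orbits}
We first pass to a convenient subalgebra. For the classification of real simple Lie algebras and their restricted roots we refer to \cite[Chapter VI and Appendix C]{Knapp}.

\begin{lemma}\label{Lem=Orbits}
There is a simple subalgebra $\fq\subseteq\fg$, with maximal split abelian subspace $\fa$ and reduced restricted root system $\Sigma$, which has the following property. For every $\alpha\in\Sigma$ there is a simple subalgebra $\fa\subseteq\fs\subseteq\fq$ with restricted root system $\Sigma$ such that $\dim\fs_{\pm\alpha}=1$ and
\begin{equation}\label{Eqn=Orbit}
\dim[F,\fs]\geq2\hh-2\qquad\text{for }0\neq F\in\fs_{-\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
If $\fg$ is split, take $\fq=\fg$. If $\fg$ is complex, take a split real form. In the remaining cases we choose $\fq$ as follows.
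\[
\begin{array}{l|l|c}
\fg&\fq&\hh\\ \hline
\mathfrak{sl}(r+1,\mathbb H),\ \mathfrak e_{6(-26)}&\mathfrak{sl}(r+1,\R)&r+1\\
\mathfrak{so}(r,s),\ s\geq r+2&\mathfrak{so}(r,r+2)&2r\\
\mathfrak{su}(r,s),\ \mathfrak{sp}(r,s),\ \mathfrak{so}^\ast(4r),\ \mathfrak{so}^\ast(4r+2)&\mathfrak{su}(r,r)&2r\\
\mathfrak e_{6(-14)},\ \mathfrak e_{7(-25)}&\mathfrak{su}(r,r)&2r\\
\mathfrak e_{6(2)},\ \mathfrak e_{7(-5)},\ \mathfrak e_{8(-24)}&\mathfrak e_{6(2)}&12
\end{array}
\]
In every case $\fq_\C$ is simple with dual Coxeter number $\hh$. Its nonzero nilpotent orbits therefore have dimension at least $2\hh-2$ \cite{Wang}. So $\fs=\fq$ works whenever $\dim\fq_\alpha=1$.

This leaves the short roots of $\mathfrak{so}(r,r+2)$, $\mathfrak{su}(r,r)$ and $\mathfrak e_{6(2)}$. For these we take the split subalgebras $\fs=\mathfrak{so}(r,r+1)$, $\mathfrak{sp}(2r,\R)$ and $\mathfrak f_{4(4)}$, which have the same real rank and root system as $\fq$. A short root vector of $\fs$ lies in the orbit labelled $(3,1^{2r-2})$, $(2^2,1^{2r-4})$ and $\widetilde A_1$ respectively. These orbits have dimensions $4r-2$, $4r-2$ and $22$ \cite[Chapters 6 and 8]{CM}, which equal $2\hh-2$.
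\end{proof}

Fix positive roots $\Sigma^+$ with simple roots $\Delta$. Write $\fq=\overline\fn\oplus\fq_0\oplus\fn$ for the decomposition into negative, zero and positive weight spaces of $\fa$. Let $H_\alpha\in\fa$ be the coroot of $\alpha$, and fix a norm on $\fg$.

\subsection{Proof of Theorem A}
Call $m\in C_b(G)$ {\it regular} if $\Vert m\Vert_{S_p}\leq1$ and
\begin{equation}\label{Eqn=Lipschitz}
|m(e^Xge^Y)-m(g)|\leq|X|+|Y|,\qquad g\in G,\ X,Y\in\fg.
\end{equation}
The main step says that such a function is almost constant deep inside the Weyl chamber.

\begin{lemma}[Key Lemma]\label{KeyLemma}
There is $c>0$ such that the following holds. Let $m$ be regular, let $R\geq0$, and let $H\in\fa$ satisfy $\beta(H)\geq R$ for all $\beta\in\Delta$. Then
\[
|m(e^{H+\tau H_\alpha})-m(e^H)|\lesssim e^{-cR},\qquad\alpha\in\Delta,\quad0\leq\tau\leq\log2.
\]
\end{lemma}

We prove it in Section \ref{Sect=Key}.

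\begin{proof}[Proof of Theorem A, assuming Lemma \ref{KeyLemma}]
We may assume that $\Vert m\Vert_{S_p}<\infty$. Fix a probability density $\theta\in C_c^\infty(G)$ and set
\[
m'(g)=\iint\theta(s)\theta(t)m(sgt)\,ds\,dt.
\]
Then $m'\in C_0(G)$, and $m'/(C\Vert m\Vert_{S_p})$ is regular for a constant $C$ depending only on $\theta$.

Let $H_0\in\fa$ satisfy $\beta(H_0)=1$ for all $\beta\in\Delta$. It is a positive linear combination of the simple coroots. So we can pass from $RH_0$ to $(R+1)H_0$ by a bounded number of steps as in Lemma \ref{KeyLemma}, during which all simple roots stay above $R-O(1)$. Summing over $R,R+1,\ldots$ and using $m'\in C_0(G)$, we get for large $R$
\[
|m'(e^{RH_0})|\lesssim e^{-cR}\Vert m\Vert_{S_p}.
\]
Take $R=c_1\log\rho$ with $c_1>0$ small. For large $\rho$, all points $se^{RH_0}t$ with $s,t$ in the support of $\theta$ lie in $B_\rho^G$, so the left hand side is at least $\frac12$. This proves the estimate for large $\rho$. For bounded $\rho$ it follows from $\Vert m\Vert_{S_p}\geq|m(e)|\geq\frac12$.

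Thus $G$ fails $\AP_p$. The remaining assertions follow from duality and the results quoted in Section \ref{Sect=Lattices}.
\end{proof}

\section{Proof of the key lemma}\label{Sect=Key}

\subsection{Multipliers on a Heisenberg group}
The next lemma is a flat version of the estimates of \cite{Laf}, \cite{LdlS} and \cite{dLdlS}. It is important that it tolerates an error which is only small pointwise. For an integer $\nu\geq1$ and $L\geq1$ set
\[
\Omega_1=[0,L]^\nu\times[0,L^2],\qquad\Omega_2=[0,L]^\nu\times[-(\nu+1)L^2,L^2].
\]

\begin{lemma}\label{Lem=Heisenberg}
Let $2+\frac2\nu<p<\infty$. There are $C,\epsilon_0>0$ with the following property. Let $M\in C(\Omega_1\times\Omega_2)$ be a Schur multiplier of norm at most $1$ on $S_p$. Let $f\in C[0,1]$, and suppose that
\[
|M(x,s;y,u)-f(t)|\leq\eta\qquad\text{whenever }t:=s+u+x\cdot y\in[0,1].
\]
Then $|f(t)-f(0)|\leq CL^{-\epsilon_0}+2\eta$ for all $t\in[0,1]$.
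\end{lemma}

\begin{proof}
Let $\kappa\in C_c^\infty(0,1)$ satisfy $\int\kappa=0$ and $\Vert\kappa\Vert_1\leq2$, so that $|\widehat\kappa(\xi)|\leq2\min(1,|\xi|)$. Let $A:L_2(\Omega_2)\rightarrow L_2(\Omega_1)$ have kernel $\kappa(s+u+x\cdot y)$.

Put $T=4(\nu+2)L^2$. Then $A$ is a corner of the operator on $L_2([0,L]^\nu\times\R/T\Z)$ defined by the $T$-periodization of $\kappa$. Taking Fourier series in $s$ and $u$ identifies the latter, up to unitaries, with
\[
\bigoplus_{\xi\in\frac{2\pi}T\Z\setminus\{0\}}\widehat\kappa(\xi)\mathcal F_\xi,
\]
where $\mathcal F_\xi$ has kernel $e^{i\xi x\cdot y}$ on $[0,L]^\nu$. We have $\Vert\mathcal F_\xi\Vert_2=L^\nu$, and $\Vert\mathcal F_\xi\Vert_\infty\leq(2\pi/|\xi|)^{\nu/2}$ by the Plancherel identity. Set $b=\nu(p-2)/2>1$ and fix $0<\epsilon<\min(1,b-1)$. Then
\[
\Vert A\Vert_p^p\lesssim L^{2\nu}\sum_\xi|\xi|^{\epsilon-b}\lesssim L^{2\nu}T^{b-\epsilon}\lesssim L^{\nu p-2\epsilon}.
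\]

Let $I$ be the integral of $M(x,s;y,u)\kappa(s+u+x\cdot y)$ over $\Omega_1\times\Omega_2$. Testing the Schur product of $M$ and $A$ on constant functions gives
\[
|I|\leq\Vert A\Vert_p\,|\Omega_1|^{\frac12}|\Omega_2|^{\frac12}\lesssim L^{2\nu+2-2\epsilon/p}.
\]
On the other hand, for fixed $x,s,y$ the variable $t$ covers $[0,1]$ as $u$ varies. Hence $|L^{-2\nu-2}I-\int f\kappa|\leq2\eta$. It remains to let $\kappa$ approximate the difference of the point masses at $t$ and $0$.
\end{proof}

\subsection{Proof of Lemma \ref{KeyLemma}}
Fix $\alpha\in\Delta$ and let $\fs$ be as in Lemma \ref{Lem=Orbits}. Choose an $\mathfrak{sl}_2$-triple $(E,H_\alpha,F)$ with $E\in\fs_\alpha$ and $F\in\fs_{-\alpha}$. Decompose
\[
\fs=\overline\fu\oplus\fl\oplus\fu,\qquad\fl=\R F\oplus\fs_0\oplus\R E,\qquad\fu=\bigoplus_{\beta\in\Sigma^+\setminus\{\alpha\}}\fs_\beta,
\]
with $\overline\fu$ the sum of the opposite root spaces. As $\alpha$ is simple, $\fl$ normalizes $\fu$ and $\overline\fu$.

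\vspace{0.2cm}

\noindent{\it Step 1: the commutator form.} Let $B$ be the Killing form of $\fs$. For $X\in\fu$ and $Y\in\overline\fu$, the $E$-coordinate of $[X,Y]$ is
\[
\frac{B([F,X],Y)}{B(F,E)}=-\frac{B(X,[F,Y])}{B(F,E)}.
\]
Since $B$ puts $\fu$ and $\overline\fu$ in duality, the rank of this bilinear form equals the rank of $\ad_F$ on $\fu$, and also on $\overline\fu$. The rank of $\ad_F$ on $\fl$ is $2$. By \eqref{Eqn=Orbit} the form has rank at least $\nu:=\hh-2$. So there are linear maps $X:\R^\nu\rightarrow\fu$ and $Y:\R^\nu\rightarrow\overline\fu$ such that $[X(x),Y(y)]$ has $E$-coordinate $x\cdot y$.

\vspace{0.2cm}

\noindent{\it Step 2: an approximate Heisenberg group.} Let $L$ be large, and put $\delta=L^{-8}$ and $d=\exp(-\log(\delta)H_\alpha)$. Then $\Ad_dE=\delta^{-2}E$, while $\Ad_d$ is uniformly bounded on $\R F\oplus\fs_0$. For $(x,s)\in\Omega_1$ and $(y,u)\in\Omega_2$ define
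\[
g(x,s)=e^{sE}\,d\,e^{\delta X(x)},\qquad h(y,u)=e^{\delta Y(y)}\,d^{-1}e^{uE}e^F.
\]
We claim that there is a constant $N$ such that, whenever $t=s+u+x\cdot y\in[0,1]$,
\begin{equation}\label{Eqn=Bruhat}
g(x,s)h(y,u)=\overline n\,e^{\log(1+t)H_\alpha}e^{V_0}\,n,
\end{equation}
where $V_0\in\fq_0$ has norm $O(L^{-1})$, and $\overline n$ and $n$ are each products of three exponentials of elements of norm $O(L^N)$ in $\overline\fn$ and $\fn$ respectively.

Indeed, near the identity we may factor
\[
e^{\delta X(x)}e^{\delta Y(y)}=e^{\overline W}e^Ze^W,\qquad\overline W\in\overline\fu,\ Z\in\fl,\ W\in\fu,
\]
with $\overline W,Z,W$ analytic in $(\delta x,\delta y)$. Comparing terms up to order two in the Baker--Campbell--Hausdorff formula shows that $Z$ is the $\fl$-component of $\delta^2[X(x),Y(y)]$, up to $O(\delta^3L^3)$. Hence $e^Z=e^{\delta^2(x\cdot y)E}e^{Z'}$, where $Z'\in\fl$ has norm $O(\delta^2L^2)$ and $E$-coordinate $O(\delta^3L^3)$. Therefore
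\[
de^Zd^{-1}=e^{(x\cdot y)E}e^{Z''},\qquad Z''\in\fl,\quad|Z''|\lesssim\delta L^3.
\]
On $\fl$ we have $\ad_E^3=0$, so $V=\Ad_{\exp(-uE)}Z''$ has norm $O(\delta L^7)=O(L^{-1})$. Moving $e^{\overline W}$ to the left and $e^W$ to the right, we obtain
\[
g(x,s)h(y,u)=e^{\overline W'}\,e^{tE}e^Ve^F\,e^{W'},
\]
with $\overline W'\in\overline\fu$ and $W'\in\fu$ bounded by a fixed power of $L$.

For $t\in[0,1]$ we have
\[
e^{tE}e^F=e^{\frac1{1+t}F}\,e^{\log(1+t)H_\alpha}\,e^{\frac t{1+t}E}.
\]
This is immediate in $\SL(2,\R)$, and it lifts to the universal cover by continuity in $t$. Consequently
\[
e^{tE}e^Ve^F=e^{\frac1{1+t}F}\,e^{\log(1+t)H_\alpha}\,e^{V'}\,e^{\frac t{1+t}E},\qquad V'\in\fl,\quad|V'|\lesssim L^{-1}.
\]
Finally, factor $e^{V'}=e^{V_-}e^{V_0}e^{V_+}$ with $V_-\in\R F$, $V_0\in\fs_0$ and $V_+\in\R E$ of norm $O(L^{-1})$. Moving $e^{V_-}$ past $e^{\log(1+t)H_\alpha}$ proves \eqref{Eqn=Bruhat}.

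\vspace{0.2cm}

\noindent{\it Step 3: contraction of the error terms.} We may assume that $R$ is large. Put $a=e^{H/2}$ and
\[
M(x,s;y,u)=m(a\,g(x,s)\,h(y,u)\,a),\qquad f(t)=m(e^{H+\log(1+t)H_\alpha}).
\]
Then $M$ is a Schur multiplier of norm at most $1$ on $S_p$. Since $a$ commutes with $e^{V_0}$, \eqref{Eqn=Bruhat} gives
\[
a\,g(x,s)h(y,u)\,a=(a\overline na^{-1})\,e^{H+\log(1+t)H_\alpha}\,e^{V_0}\,(a^{-1}na).
\]
Both $\Ad_a$ on $\overline\fn$ and $\Ad_{a^{-1}}$ on $\fn$ have norm $O(e^{-R/2})$. So by \eqref{Eqn=Lipschitz},
\[
|M(x,s;y,u)-f(t)|\lesssim L^{-1}+L^Ne^{-R/2}\qquad\text{whenever }t\in[0,1].
\]
Choose $L=e^{R/(2N+2)}$. As $p>p_G=2+\frac2\nu$, Lemma \ref{Lem=Heisenberg} yields
\[
|f(t)-f(0)|\lesssim L^{-\epsilon_0}+L^{-1},\qquad t\in[0,1].
\]
This proves Lemma \ref{KeyLemma}, and with it Theorem A. \qed

\end{document}
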